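\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\LP}{\mathbb{P}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
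\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Nt}{\widetilde{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sign}

\begin{document}

\title[Stochastic Navier--Stokes equations without strong solutions]{Beyond the critical variational setting: stochastic Navier--Stokes equations without probabilistically strong Leray--Hopf solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical variational setting provides a unique, probabilistically strong solution to the stochastic Navier--Stokes equations on $\R^3$ with dissipation $(-\Delta)^\gamma$ if $\gamma\geq 5/4$. We show that existence and uniqueness both fail for $1\leq\gamma<5/4$, and hence for the classical equations. First, there are a deterministic force and an additive Wiener or jump noise, both in the energy class, for which no Leray--Hopf solution starting from rest is adapted to the noise, even for a short time. Second, there is one deterministic force for which uniqueness in law fails for every Lipschitz noise coefficient, and in particular for every additive trace class Wiener noise. Both results follow from a programming theorem: the force can be chosen so that the flow applies a prescribed nonlinear map to its own state while passing from one length scale to the next.
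\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The variational approach to stochastic evolution equations produces a solution on any given stochastic basis. This solution is unique and \emph{probabilistically strong}: its value at time $t$ is determined by the data and by the noise up to time $t$. Compactness methods apply to more equations, but they only give martingale solutions, for which the filtration is part of the unknown. We study what is really lost on leaving the variational range.

\subsection{Supercritical nonlinearities}
Let $(\cV,\cH,\cV^*)$ be a Gelfand triple and let $\|\cdot\|_\theta$ be the norm of $[\cV^*,\cV]_\theta$. Extending work of Agresti and Veraar \cite{AV}, Bechtel, Germ and Veraar \cite{BGV} proved global well-posedness for coercive equations with L\'evy noise whose nonlinear drift satisfies
\begin{equation}\label{eq:crit}
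\|F(u)-F(v)\|_\alpha\leq C\big(1+\|u\|_\beta^\rho+\|v\|_\beta^\rho\big)\|u-v\|_\beta,\qquad (2\beta-1)(\rho+1)\leq 1+2\alpha .
\end{equation}
The natural test case for this condition is the system
\begin{equation}\label{eq:NS}
du+\big[Au+B(u,u)\big]\,dt=f\,dt+dM,\qquad u(0)=0,
\end{equation}
on $\R^3$. Here $A=(-\Delta)^\gamma$, $B(u,v)=\LP(u\cdot\nabla v)$, $\LP$ is the Leray projection, and $M$ is the noise. We write $H^s$ for the Sobolev space of divergence free fields, and we put $\cH=H^0$ and $\cV=H^\gamma$. The norm of $\cH$ is $|\cdot|$.

For $\gamma\geq5/4$, condition \eqref{eq:crit} holds with $(\alpha,\beta,\rho)=(0,3/4,1)$. In this case \cite[Theorem 7.1]{BGV} gives a unique global solution with paths in $D([0,\infty);\cH)\cap L^2_{\rm loc}([0,\infty);\cV)$, on every stochastic basis, whenever
\begin{equation}\label{eq:data}
\begin{gathered}
M(t)=\int_0^t g\,dW+\int_0^t\!\!\int_Z h\,\Nt(dz,ds),\\
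f\in L^1(\R_+;\cH),\qquad g\in L^2(\R_+;\cH),\qquad h\in L^2(\R_+\times Z;\cH).
\end{gathered}
\end{equation}
Here $W$ is a real Brownian motion and $\Nt$ is a compensated Poisson measure with $\sigma$-finite characteristic measure $\nu$ on $Z$. For $\gamma<5/4$ the nonlinearity is supercritical. This includes the Navier--Stokes equations, for which $\gamma=1$.

\subsection{Our goal}
Two questions have accompanied the supercritical theory for a long time; see \cite{Fl}.
\begin{enumerate}[(a)]
\item\label{q:a} Is there always a probabilistically strong solution in the energy class?
\item\label{q:b} Does a sufficiently rich noise restore uniqueness in law in this class?
\end{enumerate}
Question \eqref{q:a} goes back to Bensoussan and Temam \cite{BT}. They selected a solution measurably in the noise path, but their selection need not be adapted. Question \eqref{q:b} motivated the construction of strong Feller Markov selections in \cite{DD,FR}. We answer both questions in the negative for equations with a deterministic force $f\in L^1(\R_+;\cH)$, in the whole range $1\leq\gamma<5/4$.

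\subsection{The setting and main results}
We use Leray's notion of solution, and we allow it to be local in time.

\begin{definition}\label{def:LH}
Let $M$ be a c\`adl\`ag $\cH$-valued square integrable martingale with $M(0)=0$. A \emph{Leray--Hopf solution} of \eqref{eq:NS} consists of a stopping time $\tau>0$ and a progressively measurable process $u$ on $[0,\tau)$ with the following properties. Its paths are weakly c\`adl\`ag in $\cH$ and belong to $L^2_{\rm loc}([0,\tau);\cV)$. It satisfies \eqref{eq:NS} in the sense of distributions. Almost surely, for $s=0$, for almost every $s>0$, and for all $t\in(s,\tau)$,
\begin{equation}\label{eq:energy}
|u(t)|^2+2\int_s^t|A^{1/2}u|^2\,dr\leq|u(s)|^2+2\int_s^t\lb f,u\rb\,dr+2\int_s^t\lb u(r-),dM(r)\rb+[M]_t-[M]_s .
\end{equation}
\end{definition}

\begin{theorem}[No probabilistically strong solution]\label{thm:A}
Let $1\leq\gamma<5/4$. Let the noise be either a real Brownian motion (and $h=0$), or a Poisson random measure with $\nu(Z)=\infty$ (and $g=0$). There are deterministic data as in \eqref{eq:data}, with $f$ smooth for $t>0$, such that the following hold.
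\begin{enumerate}[\rm(1)]
\item Let $\mathscr G$ be any $\sigma$-algebra independent of the noise, and let $(\cF_t)$ be the usual augmentation of the filtration generated by $\mathscr G$ and the noise. Then \eqref{eq:NS} has no Leray--Hopf solution with respect to $(\cF_t)$.
\item There is a stochastic basis carrying the noise on which \eqref{eq:NS} has a Leray--Hopf solution, with equality in \eqref{eq:energy}.
\end{enumerate}
\end{theorem}

Thus the criticality condition is needed already for the existence part of \cite[Theorem 7.1]{BGV}.

\begin{corollary}
Let $\gamma\geq1$. Equation \eqref{eq:NS} has a Leray--Hopf solution on every stochastic basis and for all deterministic data \eqref{eq:data} if and only if $\gamma\geq5/4$.
\end{corollary}

In the second theorem the noise is arbitrary and does not depend explicitly on time. Put $\cX=H^{3/4}$.

\begin{theorem}[No uniqueness in law]\label{thm:B}
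Let $1\leq\gamma<5/4$. There are a deterministic $f\in L^1(\R_+;\cH)$, smooth for $t>0$, times $t_n\downarrow0$, operators $R_n\in\cL(\cH)$ and fields $x_+\neq x_-$ with the following property. Consider any stochastic basis with a $U$-cylindrical Wiener process $W$ and a Poisson random measure. Let $G:\cH\to\cL_2(U,\cH)$ and $J:\cX\to L^2(Z,\nu;\cX)$ be any Lipschitz maps. Then \eqref{eq:NS} with
\[
dM=G(u)\,dW+\int_Z J(u(t-))(z)\,\Nt(dz,dt)
\]
has two Leray--Hopf solutions $u^\pm$ on this basis, with equality in \eqref{eq:energy}, such that $R_nu^\pm(t_n)\to x_\pm$ almost surely. In particular, their laws are mutually singular, however the two solutions are continued.
\end{theorem}

\begin{remark}
(i) In the jump case, if $\nu$ has no atoms, one can take $f=0$ in Theorem~\ref{thm:A}. Choose increasing sets $Z_c$ with $\nu(Z_c)=c$, and add $-\mathbf 1_{Z_{|f(t)|}}(z)f(t)/|f(t)|$ to $h$. This function is square integrable. Its stochastic integral has finitely many jumps, and equals $\int_0^tf\,ds$ before the first of them.

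(ii) The force in both theorems, and the noise coefficient in Theorem~\ref{thm:A}, concentrate at small scales as $t\downarrow0$. We do not settle \eqref{q:a} for a time-independent noise, or \eqref{q:b} for $f=0$ and Wiener noise. Transport noise is not covered by Theorem~\ref{thm:B}.
\end{remark}

\subsection{Overview of the paper and the method of proof}
Our forces act in infinitely many stages which accumulate at $t=0$, at smaller and smaller length scales. Supercriticality makes their total size finite. Between two stages the flow is close to one of two states, so it stores a sign $s_n$. In Theorem~\ref{thm:B} each stage copies this sign and corrects small errors, so that the noise cannot erase it. In Theorem~\ref{thm:A} each stage multiplies it by the sign $\xi_n$ of a noise increment:
\begin{equation}\label{eq:Ts}
s_{n-1}=\xi_n s_n\qquad\text{for all large }n .
\end{equation}
This is Tsirelson's equation \cite{Ts,Yor} on the group $\{\pm1\}$, and it has no solution adapted to the noise. For non-existence we must show that \emph{every} Leray--Hopf solution obeys \eqref{eq:Ts}. We achieve this by starting each stage with a waiting period in which all solutions become small and regular.

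The main work is to build the stages. After the preliminaries in Section~\ref{sec:prelim}, we prove in Section~\ref{sec:linear} that the linearized Euler operators generate a dense Lie algebra. We use this to obtain a linear amplifier and a linear attenuator, each with a simple leading eigenvalue. In Section~\ref{sec:program} we iterate them to write and read a number, and we use the nonlinearity to square it. The outcome is the programming theorem, Theorem~\ref{thm:program}. Sections~\ref{sec:A} and~\ref{sec:B} contain the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}.

\subsection{Related literature on the supercritical regime}
Martingale solutions were constructed in \cite{FG,MiR}, and conditional uniqueness with L\'evy noise is studied in \cite{CG}. Hofmanov\'a, Zhu and Zhu \cite{HZZ1} obtained probabilistically strong solutions by convex integration, but these are not Leray--Hopf solutions. We know of no earlier non-existence result for question \eqref{q:a}.

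Albritton, Bru\'e and Colombo \cite{ABC} proved non-uniqueness of forced Leray--Hopf solutions, following ideas of Jia and \v Sver\'ak \cite{JS} and Vishik \cite{Vi}. Khor, Miao and Su \cite{KMS} extended this to $\gamma<5/4$. Their linear instability theorem, recalled as Theorem~\ref{thm:ABC}, is the one deep result that we import. A computer-assisted proof of non-uniqueness for the unforced deterministic equations was presented in \cite{HWY}. The works closest to Theorem~\ref{thm:B} are \cite{BJLZ,HZZ2}. They prove joint non-uniqueness in law for additive and for linear multiplicative noise, with a force that is built from the noise. Our force is deterministic and is the same for all noise coefficients. In the opposite direction, suitable transport noise prevents blow-up with high probability \cite{FL,Ag}.

Several ideas below have precursors. Tao \cite{Tao} proposed to program a fluid across scales. Mailybaev and Raibekas \cite{MR} studied a model in which randomness emerges from infinitely small scales. Lie brackets were used to control fluids by Agrachev and Sarychev \cite{AS}. The oscillating commutator in Lemma~\ref{lem:Lie} is a form of the anisotropic kinetic alpha effect \cite{FSS}. The use of finite rank limits of normalized powers is standard for operator semigroups \cite{RR}.

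\section{Preliminaries}\label{sec:prelim}

From now on $1\leq\gamma<5/4$ and $\sigma:=5/2-2\gamma\in(0,1/2]$. We write $\|\cdot\|$ for the norm of $\cX$, and we call the elements of $\cD=\bigcap_sH^s$ \emph{smooth}. Balls in $\cX$ are taken in its complexification, but Leray--Hopf solutions are always real. The operator $x\mapsto\lb\phi,x\rb\psi$ is denoted by $\psi\otimes\phi$.

\subsection{Mild solutions}
A \emph{mild solution} on $[s,T]$ with data $(x,f,\zeta)$ is a bounded measurable function $u:[s,T]\to\cX$ such that
\begin{equation}\label{eq:mild}
u(t)=e^{-(t-s)A}x+\int_s^te^{-(t-r)A}\big(f-B(u,u)\big)\,dr+\zeta(t).
\end{equation}
Here $x\in\cX$, $f\in L^1(s,T;\cX)$, and $\zeta$ is bounded and measurable with values in $\cX$. For \eqref{eq:NS} one takes $\zeta(t)=\int_s^te^{-(t-r)A}\,dM(r)$. Since $\cX\hookrightarrow L^4$,
\begin{equation}\label{eq:bilinear}
\|B(u,v)\|_{H^{-1}}\leq C\|u\|\|v\|,\qquad\|e^{-tA}B(u,v)\|\leq C(1+t^{-7/8})\|u\|\|v\| .
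\end{equation}
The following facts are standard consequences of \eqref{eq:bilinear}, the singular Gronwall lemma and the implicit function theorem. Mild solutions are unique. The data which admit a mild solution form an open set, on which the solution depends holomorphically on the data. Small data have small solutions, uniformly over intervals of bounded length.

\begin{lemma}\label{lem:LH}
Let $f\in L^1(\R_+;\cH)\cap L^1_{\rm loc}((0,\infty);\cX)$.
\begin{enumerate}[\rm(1)]
\item Let $\tau>0$ be a stopping time. Let $u$ be adapted and a mild solution on every compact subinterval of $(0,\tau)$. Suppose that $\mathbf 1_{\{t_n<\tau\}}|u(t_n)|\to0$ in $L^2(\Omega)$ for some $t_n\downarrow0$. Then $u$ is a Leray--Hopf solution, with equality in \eqref{eq:energy}.
\item Suppose that for each $s>0$ the increments of $M$ after time $s$ lie in a fixed finite dimensional subspace of $\cD$. Let $u$ be a Leray--Hopf solution. Almost surely the following holds. If \eqref{eq:energy} is valid from a time $s>0$, and $\bar u$ is a mild solution on $[s,T]\subset(0,\tau)$ with $\bar u(s)=u(s)$, then $u=\bar u$ on $[s,T]$.
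\end{enumerate}
\end{lemma}

In (2) the function $\zeta$ is defined pathwise, by integration by parts.

\begin{proof}
(1) By \eqref{eq:bilinear}, $B(u,u)$ is locally bounded in $\cV^*$. After localization, the linear theory and It\^o's formula \cite[Theorem 4.6, Corollary 2.10]{BGV} show that $u$ is c\`adl\`ag in $\cH$, is locally square integrable in $\cV$, and satisfies \eqref{eq:energy} with equality on $[t_n,\tau)$. The Burkholder--Davis--Gundy inequality gives
\[
\E\sup_{[t_n,t\wedge\tau)}|u|^2+\E\int_{[t_n,t\wedge\tau)}|A^{1/2}u|^2\,dr\leq C\Big(\E\mathbf 1_{\{t_n<\tau\}}|u(t_n)|^2+\|f\|^2_{L^1(0,t;\cH)}+\E[M]_t\Big).
\]
Hence $u(0+)=0$, and we can let $n\to\infty$ in the equation and in the energy equality.

(2) Fix a rational $s_0\in(0,s)$ and put $m=M-M(s_0)$. Apply the product rule for real semimartingales to $\lb u,m\rb$ and $|m|^2$, and combine the result with \eqref{eq:energy}. All stochastic integrals and brackets cancel. What remains is the usual energy inequality for $v=u-m$, which solves $\partial_tv+Av+B(v+m,v+m)=f-Am$ pathwise. As $\bar u\in L^\infty(s,T;L^4)$, Serrin's argument \cite{Se} applies. For $w=u-\bar u$ it gives
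\[
|w(t)|^2+2\int_s^t|A^{1/2}w|^2\leq2\int_s^t\|\bar u\|_{L^4}\|w\|_{L^4}\|\nabla w\|_{L^2}\leq\int_s^t\big(|A^{1/2}w|^2+C|w|^2\big).
\]
So $w=0$.
\end{proof}

\subsection{Protocols}\label{ss:protocols}
A \emph{frame change} with factor $\Lambda>0$ is an operator
\[
(Su)(x)=\Lambda^{2\gamma-1}O^{-1}u(\Lambda Ox),\qquad O\in SO(3).
\]
If $u$ solves the deterministic equation with force $f$, then $Su(\Lambda^{2\gamma}\cdot)$ solves it with force $\Lambda^{2\gamma}Sf(\Lambda^{2\gamma}\cdot)$. Both the $\cH$-norm of the solution and the $L^1(\cH)$-norm of the force are multiplied by $\Lambda^{-\sigma}$.

\begin{definition}
A \emph{protocol} $\pi$ consists of a duration $t_\pi\geq0$, a real force $f_\pi\in C_c^\infty((0,t_\pi);\cD)$, and a frame change $S_\pi$ with factor $\Lambda_\pi\geq1$. Its \emph{map} is $\Phi_\pi(x)=S_\pi u(t_\pi)$. It is defined when the mild solution $u$ with data $(x,f_\pi,0)$ exists on $[0,t_\pi]$. The \emph{size} of $\pi$ is
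\[
|\pi|=\Lambda_\pi^{-2\gamma}t_\pi+\Lambda_\pi^{-\sigma}\|f_\pi\|_{L^1(\cH)}.
\]
\end{definition}

Running $\pi$ and then $\pi'$ in the new frame gives a protocol $\pi'\pi$. Its map is $\Phi_{\pi'}\circ\Phi_\pi$, and
\begin{equation}\label{eq:size}
|\pi'\pi|\leq|\pi'|+\Lambda_{\pi'}^{-\sigma}|\pi| .
\end{equation}

Let $\Pi_1,\Pi_2,\dots$ be protocols with bounded sizes and factors at least $2$. We run them in \emph{reverse order} as follows. Put
\begin{equation}\label{eq:stages}
R_n=(S_{\Pi_1}\cdots S_{\Pi_n})^{-1},\qquad\ell_n=(\Lambda_{\Pi_1}\cdots\Lambda_{\Pi_n})^{-1},\qquad t_n=\sum_{m>n}\ell_m^{2\gamma}t_{\Pi_m}.
\end{equation}
\emph{Stage $n$} is the interval $[t_n,t_{n-1}]$. In the \emph{variables of stage $n$}, a solution $u$ becomes $u_n(t)=R_nu(t_n+\ell_n^{2\gamma}t)$. We define $f$ by requiring that it equals $f_{\Pi_n}$ in these variables, and that it vanishes after $t_0$. Then $t_n\downarrow0$, the force is smooth for $t>0$, and $\|f\|_{L^1(\cH)}\leq\sum_n\ell_{n-1}^\sigma|\Pi_n|<\infty$.

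A \emph{background} is a real divergence free field $a\in C_c^\infty((0,t_\pi)\times\R^3)$. A protocol is \emph{neutral} if $f_\pi=\partial_ta+Aa+B(a,a)$ for some background $a$. In this case $\Phi_\pi(0)=0$. The first two derivatives of $\Phi_\pi$ at $0$ are obtained by solving
\begin{equation}\label{eq:var}
\partial_tw+Aw=L_aw,\qquad\partial_t\chi+A\chi=L_a\chi-2B(w,w),
\end{equation}
and applying $S_\pi$. Here
\[
L_aw=-B(a,w)-B(w,a).
\]
If $t_\pi>0$, parabolic smoothing shows that $\Phi_\pi'(0)$, and $\Phi_\pi''(0)(w,\cdot)$ for $w\in\cD$, are bounded from $H^{-k}$ to $H^k$ for every $k$. The operators $\Phi'_\pi(0)$ of all neutral protocols form a semigroup $\cT\subset\cL(\cH)$.

\section{The linearized problem}\label{sec:linear}

\subsection{The Lie algebra of linearized Euler operators}
Let $\fg$ be the real Lie algebra generated by the operators $L_a$, where $a\in C_c^\infty(\R^3)$ is divergence free. Its elements and their adjoints map $\cD$ into itself. If $\sD\phi$ denotes the symmetric part of $\nabla\phi$, then
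\begin{equation}\label{eq:La}
\lb\phi,L_aw\rb=2\int\sD\phi(a,w)\,dx .
\end{equation}

\begin{lemma}\label{lem:Lie}
Let $w_1,\dots,w_n\in\cD$ be linearly independent, and let $\phi_1,\dots,\phi_n\in\cD$. If $\sum_i\lb\phi_i,Yw_i\rb=0$ for all $Y\in\fg$, then all $\phi_i$ vanish.
\end{lemma}

\begin{proof}
For any finite family $\st=(\phi_i,w_i)_i$ of smooth pairs, put $\st(Y)=\sum_i\lb\phi_i,Yw_i\rb$. Define its kernel by
\[
F(x,y)(R,\xi)=\sum_i\big(R:\sD\phi_i(x)\big)\big(\xi\cdot w_i(y)\big),
\]
where $R$ is a symmetric matrix and $\xi\in\R^3$. Call $\st$ \emph{null} if it vanishes on $\fg$. We show that a null family has $F=0$. By linear independence this gives $\sD\phi_i=0$, and hence $\phi_i=0$.

\textbf{Step 1}: a null family has $F(x,x)=0$.
Let $|\xi|=1$, $\alpha=\xi\times\beta$ and $\theta\in C_c^\infty(\R^3)$. For $m\geq1$ put
\[
a=m^{-2}\curl\big(\theta\beta\sin(m\xi\cdot x)\big),\qquad b=-m^{-1}\curl\big(\theta\beta\cos(m\xi\cdot x)\big).
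\]
Let $w\in\cD$. Up to errors $O(1/m)$ in $L^2$,
\begin{align*}
ma&=\theta\alpha\cos(m\xi\cdot x),&L_aw&=(w\cdot\xi)\theta\alpha\sin(m\xi\cdot x),\\
b&=\theta\alpha\sin(m\xi\cdot x),&m^{-1}L_bw&=-(w\cdot\xi)\theta\alpha\cos(m\xi\cdot x).
\end{align*}
The projection $\LP$ could be dropped because the fields on the right are within $O(1/m)$ of a curl. By \eqref{eq:La},
\[
\lim_{m\to\infty}\lb\phi,[L_b,L_a]w\rb=2\int\theta^2\,\sD\phi(\alpha,\alpha)\,(w\cdot\xi)\,dx .
\]
Therefore $F(x,x)(\alpha\alpha^{\mathsf T},\xi)=0$ whenever $\alpha\perp\xi$. The vector $F(x,x)(\alpha\alpha^{\mathsf T},\cdot)$ is thus quadratic in $\alpha$ and parallel to $\alpha$. So it equals $(c\cdot\alpha)\alpha$ for some $c\in\R^3$. Summing over an orthonormal basis gives $c=F(x,x)(I,\cdot)$, which is zero because $\dv\phi_i=0$.

\textbf{Step 2}: new null families.
Let $Y'$ be an operator which preserves $\cD$, together with its adjoint. Let $\st_{Y'}$ consist of the pairs $(\phi_i,Y'w_i)$ and $(-Y'^*\phi_i,w_i)$, so that $\st_{Y'}(Y)=\st([Y,Y'])$. If $\st$ is null and $Y\in\fg$, then $\st_Y$ is null. Now take
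\[
Y'w=-\LP\dv\big(\theta\,(\xi\cdot w)R\big),\qquad Y'^*\phi=\LP\big(\theta\,(R:\sD\phi)\,\xi\big).
\]
Then $\st(Y')=\int\theta(x)F(x,x)(R,\xi)\,dx$. By Step 1 every null family vanishes on $Y'$. So for null $\st$ and $Y\in\fg$ we have $\st_{Y'}(Y)=-\st_Y(Y')=0$. Hence $\st_{Y'}$ is null.

\textbf{Step 3}: use of the pressure.
Put $\sE(z)=\nabla^3(4\pi|z|)^{-1}$. Outside the support of a field $v$ one has $\LP v=\nabla^2(4\pi|\cdot|)^{-1}*v$. We apply Step 1 to $\st_{Y'}$ at a point $x$ outside the support of $\theta$, and let $\theta$ vary. This gives, for $x\neq y$ and all $R,R',\xi,\xi'$,
\[
F(x,y)(R',\xi)\,\sE(x-y)(R,\xi')+\sE(x-y)(R',\xi)\,F(y,x)(R,\xi')=0 .
\]
Since $\sE$ vanishes nowhere, $F(x,y)=c(x,y)\sE(x-y)$ with a scalar function $c$ which is smooth for $x\neq y$. Both $F$ and $\sE$ are divergence free in $y$ with respect to their last index. Hence $\sum_k\sE_{ijk}(x-y)\partial_{y_k}c=0$. The matrix $(\sum_j\sE_{ijk}(z)z_j)_{ik}$ is a nonzero multiple of $I-3zz^{\mathsf T}/|z|^2$, so it is invertible. It follows that $c(x,\cdot)$ is constant. As $F$ is bounded and $\sE$ is not, $c=0$.
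\end{proof}

Each $L_a$ generates a strongly continuous group on every $H^k$, $k\geq0$. Let $\bG$ be the group of finite products $\prod_je^{c_jL_{a_j}}$. A \emph{continuous family} in $\bG$ is such a product with fixed fields $a_j$ and with coefficients $c_j$ depending continuously on a parameter. The group acts componentwise on tuples of fields.

\begin{lemma}[Local controllability]\label{lem:control}
Let $w=(w_1,\dots,w_n)$ be smooth and linearly independent. Let $\Theta:\cX^n\to\R^m$ be a $C^1$ map on real fields. Suppose that $\Theta'(w)$ is onto and is given by pairings with smooth fields. Then there is a continuous family $(\Gamma_s)_{s\in\R^m}$ in $\bG$ such that
\[
\Theta(\Gamma_sw)=\Theta(w)+s+o(|s|).
\]
In particular, $\Theta(\bG w)$ is a neighborhood of $\Theta(w)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Lie}, no nonzero covector annihilates the space $\{\Theta'(w)Yw:Y\in\fg\}$. So there are $Y_1,\dots,Y_m\in\fg$ which are mapped to the standard basis.

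For each $Y\in\fg$ there is a continuous family with $\Gamma^Y_tv=v+tYv+o(t)$ in $\cD$ for all $v\in\cD$. Indeed, for a bracket of $k$ generators take the iterated group commutator with times $|t|^{1/k}$, reverse one time if $t<0$, and use Taylor's formula. For a sum take the product. Put $\Gamma_s=\prod_i\Gamma^{Y_i}_{s_i}$. The last claim follows from Brouwer's theorem.
\end{proof}

\begin{lemma}[Fast backgrounds]\label{lem:fast}
Let $(\Gamma_s)$ be a continuous family in $\bG$. There are neutral protocols of duration $1/k$, without frame change, whose maps satisfy
\[
\Phi_{s,k}'(0)w\to\Gamma_sw,\qquad\Phi_{s,k}''(0)(w,w)\to0\qquad\text{in $\cD$ as $k\to\infty$,}
\]
for every $w\in\cD$. The left-hand sides are continuous in $s$, and the convergence is locally uniform in $s$.
\end{lemma}

\begin{proof}
Using successive bump functions in time, we write $\Gamma_s$ as the time-one map of $\partial_tw=L_{a_s(t)}w$ for a background $a_s$ on $(0,1)$. Take the background $ka_s(kt)$. In the time variable $kt$, equations \eqref{eq:var} become
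\[
\partial_tw=L_{a_s}w-k^{-1}Aw,\qquad\partial_t\chi=L_{a_s}\chi-k^{-1}\big(A\chi+2B(w,w)\big).
\]
The energy estimates in each $H^j$ are uniform in $k$. So the solutions differ from the inviscid ones by $O(1/k)$ in each $H^j$.
\end{proof}

\subsection{An amplifier and an attenuator}
The next result is \cite[Theorem 1.3]{ABC} for $\gamma=1$. For $1<\gamma<5/4$ it is the linear instability theorem of \cite{KMS}.

\begin{theorem}[\cite{ABC,KMS}]\label{thm:ABC}
There are a real divergence free $\bar U\in C_c^\infty(\R^3)$, a number $\lambda$ with $\operatorname{Re}\lambda>0$, and a nonzero complex field $\eta\in\cV$ such that
\[
\lambda\eta=\tfrac1{2\gamma}(2\gamma-1+x\cdot\nabla)\eta-A\eta+L_{\bar U}\eta .
\]
\end{theorem}

We need no information on the multiplicity of $\lambda$ or on the rest of the spectrum.

\begin{proposition}\label{prop:amp}
There are neutral protocols $\pi_\pm$ with factors at least $2$, numbers $0<\mu_-<1<\mu_+$, and real fields $\phi_\pm,\psi_\pm\in\cD$, such that $T_\pm=\Phi_{\pi_\pm}'(0)$ satisfy
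\[
(T_\pm/\mu_\pm)^n\to\psi_\pm\otimes\phi_\pm\quad\text{in }\cL(\cX),\qquad\lb\phi_\pm,\psi_\pm\rb=1,\qquad\lb\phi_\pm,\psi_\mp\rb\neq0 .
\]
\end{proposition}

\begin{proof}
Let $\cT^\sharp$ be the closure of $\{cT:c>0,\ T\in\cT\}$ in $\cL(\cH)$. It is a semigroup. We write $r(\cdot)$ for the spectral radius.

\textbf{Step 1}: finite rank limits.
Let $S$ be the dilation with factor $2$. On $I=[1,4^\gamma]$ consider
\[
a(t,x)=\theta(t)\,t^{\frac1{2\gamma}-1}\,\bar U\big(xt^{-\frac1{2\gamma}}\big),\qquad0\leq\theta\leq1 .
\]
Let $T_\theta$ be the propagator of $\partial_tw+Aw=L_aw$ over $I$, followed by $S$. By the energy estimate, $T_\theta\in\cL(\cH)$ depends continuously on $\theta\in L^2(I)$. By Duhamel's formula, smoothing and the compact support of $\bar U$, the operator $T_\theta-T_0$ is compact. Moreover $\|T_0\|_{\cL(\cH)}\leq2^{-\sigma}<1$. So outside the disc of radius $2^{-\sigma}$ the spectrum of $T_\theta$ consists of isolated eigenvalues of finite multiplicity. Consequently $\max(r(T_\theta),2^{-\sigma})$ is continuous in $\theta$.

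For $\theta\equiv1$, the function $t^{\lambda+\frac1{2\gamma}-1}\eta(xt^{-\frac1{2\gamma}})$ is a solution, so $r(T_1)\geq4^{\gamma\operatorname{Re}\lambda}>1$. Approximate $1$ by a function in $C_c^\infty((1,4^\gamma))$, and then multiply this function by a constant in $(0,1)$. We obtain $K_\pm\in\cT$, coming from protocols with factor $2$, such that
\[
2^{-\sigma}<r(K_-)<1<r(K_+).
\]
The peripheral spectrum of $K_\pm$ has a Riesz projection of finite rank. Hence $K_\pm^n/\|K_\pm^n\|$ converges along a subsequence to a nonzero finite rank operator $P_\pm\in\cT^\sharp$. The ranges of $P_\pm$ and $P_\pm^*$ are spanned by generalized eigenvectors for nonzero eigenvalues, so they are smooth.

\textbf{Step 2}: a projection of rank one.
Write $P_+=\sum_{i=1}^dw_i\otimes v_i$, where $d$ is the rank, and put $\mathsf M(\Gamma)=(\lb v_i,\Gamma w_j\rb)_{ij}$. Let $\mathcal M$ be the closure of the positive multiples of finite products of these matrices, with $\Gamma\in\bG$. By Lemma~\ref{lem:fast}, $\Gamma P_+\in\cT^\sharp$. Considering $P_+\Gamma_1P_+\cdots\Gamma_kP_+$, we see that
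\[
\sum_{i,j}\mathsf M_{ij}\,w_i\otimes v_j\in\cT^\sharp\qquad\text{for all }\mathsf M\in\mathcal M .
\]

By Lemma~\ref{lem:control}, $\mathcal M$ has an interior point $\mathsf M$. We may take it invertible, with distinct eigenvalues whose arguments are rational multiples of $2\pi$. Along the multiples of some integer, $\mathsf M^n/r(\mathsf M)^n$ tends to a nonzero projection $\mathsf P$. Let $\mathsf P_1$ be a real projection of rank one with $\mathsf P\mathsf P_1=\mathsf P_1\mathsf P=\mathsf P_1$. For small $\eps>0$ we have $\mathsf M(I+\eps\mathsf P_1)\in\mathcal M$. Multiplying on the left by $\mathsf M^{n-1}/r(\mathsf M)^n$ gives $\mathsf P+\eps\mathsf P_1\in\mathcal M$ in the limit. The normalized powers of this matrix tend to $\mathsf P_1$. So $\mathsf P_1\in\mathcal M$.

Thus $\cT^\sharp$ contains some $w\otimes v\neq0$ with $w,v\in\cD$. By Lemmas~\ref{lem:control} and~\ref{lem:fast} we may replace $w$ by $\Gamma w$ and assume that $\lb v,w\rb\neq0$. The square of $w\otimes v$ is then a positive multiple of a projection $Q=\psi\otimes\phi\in\cT^\sharp$, with $\psi,\phi\in\cD$.

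\textbf{Step 3}: adjusting the gain.
Applying Lemmas~\ref{lem:control} and~\ref{lem:fast} twice, we find $T',T''\in\cT$, depending on the sign, with $QT'P_\pm T''Q=c_\pm Q$ and $c_\pm\neq0$. Fix $T\in\cT$ such that a positive multiple of $T$ is very close to $Q$. For large $n$ in the subsequence of Step 1, put
\[
T_\pm=(TT'K_\pm^nT''T)^2\in\cT .
\]
Then $T_\pm=c'_\pm\|K_\pm^n\|^2\,Q_\pm$, where $c_\pm'>0$ is independent of $n$ and $Q_\pm$ is as close to $Q$ as we wish. So $T_\pm$ has a simple, positive, strictly dominant eigenvalue $\mu_\pm$, comparable to $\|K_\pm^n\|^2$. Its eigenvectors $\psi_\pm$ and $\phi_\pm$ are close to $\psi$ and $\phi$. For large $n$ we get $\mu_-<1<\mu_+$. Since $T_\pm$ is smoothing, the eigenvectors are smooth and the powers converge also in $\cL(\cX)$.
\end{proof}

\section{Programming the flow}\label{sec:program}

Call a polynomial \emph{elementary} if it is a finite composition of real affine maps and of the map $z\mapsto z^2$. In the next theorem, $\cK$ reads a number from the flow and $\cU$ writes one into it.

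\begin{theorem}[Programming]\label{thm:program}
There are an open ball $\cB\subset\cX$ centered at $0$, a constant $R$, and bounded holomorphic maps
\[
\cK:\cB\to\mathbb C,\qquad\cU:\{z\in\mathbb C:|z|<2\}\to\tfrac12\cB,
\]
with the following properties.
\begin{enumerate}[\rm(1)]
\item Both maps are real on real arguments and vanish at $0$. Their derivatives at $0$ are given by smooth fields, and $(\cK\circ\cU)'(0)\neq0$.
\item For every elementary polynomial $P$ and every $\eps>0$ there is a protocol $\pi$, with $|\pi|\leq R$ and $\Lambda_\pi\geq2$, such that $\Phi_\pi(x)$ is defined and
\[
\big\|\Phi_\pi(x)-\cU\big(P(\cK(x))\big)\big\|\leq\eps\qquad\text{for all $x\in\cB$ with }|P(\cK(x))|\leq1 .
\]
\end{enumerate}
\end{theorem}

It will be essential that $R$ and $\cB$ do not depend on $P$ or $\eps$.

\subsection{Reading and writing}
Write $\Phi_\pm=\Phi_{\pi_\pm}$. The maps $\cK$ and $\cU$ are the Koenigs function of $\Phi_-$ and the Poincar\'e function of $\Phi_+$.

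\begin{lemma}\label{lem:KU}
After multiplying $\psi_+$ and dividing $\phi_+$ by a small constant, there are $\cB$, $\cK$ and $\cU$ satisfying Theorem~\ref{thm:program}(1), with $\cK'(0)=\phi_-$ and $\cU'(0)=\psi_+$, such that
\begin{align}
\mu_-^{-n}\Phi_-^n(x)&\to\cK(x)\psi_-&&\text{uniformly on $\cB$,}\label{eq:K}\\
\Phi_+^n(\mu_+^{-n}v)&\to\cU(\lb\phi_+,v\rb)&&\text{uniformly on bounded subsets of }\{|\lb\phi_+,v\rb|<2\}.\label{eq:U}
\end{align}
\end{lemma}

\begin{proof}
Drop the sign and put $Q=\psi\otimes\phi$ and $m_n=\max(1,\mu^n)$. In the equivalent norm $\|x\|_*=\sup_{n\geq0}\|(T/\mu)^nx\|$ we have $\|\Phi(x)\|_*\leq\mu(1+C\|x\|_*)\|x\|_*$ near $0$. Also $\sum_{k<n}\mu^k\leq Cm_n$. By induction there is $\eta>0$ such that $m_n\|x\|\leq\eta$ implies $\|\Phi^k(x)\|_*\leq2\mu^k\|x\|_*$ for all $k\leq n$. Summing the quadratic errors, we get
\begin{equation}\label{eq:iter}
\|\mu^{-n}\Phi^n(x)-(T/\mu)^nx\|\leq Cm_n\|x\|^2\qquad\text{if }m_n\|x\|\leq\eta .
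\end{equation}

Let $\mu<1$. On a small ball $\cB$, \eqref{eq:iter} gives
\[
\mu^{-n-l}\Phi^{n+l}(x)=(T/\mu)^l\mu^{-n}\Phi^n(x)+O(\mu^n).
\]
Letting $l\to\infty$ and then $n\to\infty$ shows that the sequence in \eqref{eq:K} is uniformly Cauchy, with limit in the range of $Q$.

Let $\mu>1$. The maps $U_n(v)=\Phi^n(\mu^{-n}v)$ are holomorphic and uniformly bounded for $\|v\|<\eta$. So they are uniformly Lipschitz for $\|v\|\leq\eta/2$. For $v$ in a bounded set and $n$ large, \eqref{eq:iter} gives
\[
U_{n+l}(v)=U_n\big((T/\mu)^lv+O(\mu^{-n})\big).
\]
If $\|Qv\|\leq\eta/4$, this equals $U_n(Qv)+O(\mu^{-n})+o(1)$ as $l\to\infty$. Hence the sequence is uniformly Cauchy, and its limit depends only on $Qv$. A small choice of $\psi_+$ gives \eqref{eq:U}, with values in $\frac12\cB$. The derivatives at $0$ follow from \eqref{eq:iter}.
\end{proof}

\subsection{A folding protocol}

\begin{lemma}\label{lem:fold}
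There is a neutral protocol whose map $\Phi_{\rm f}$ satisfies $\cK(\Phi_{\rm f}(\cU(z)))=cz^2+O(z^3)$ for some real $c\neq0$.
\end{lemma}

\begin{proof}
Let $\mathcal J\subset\cD^2$ be the set of pairs $(w,\chi)$ consisting of the first and second derivative at $0$ of $\Phi_\pi\circ\cU$, where $\pi$ is neutral and $t_\pi>0$. Its closure $\overline{\mathcal J}$ in $\cD^2$ is invariant under $\bG$ by Lemma~\ref{lem:fast}. It is also invariant under the flow \eqref{eq:var} with $a=0$.

\textbf{Step 1}: an independent pair.
Take $(w,\chi)\in\mathcal J$ with $w\neq0$, for instance $w=e^{-A}\psi_+$. Suppose that $B(\Gamma w,\Gamma w)=0$ for all $\Gamma\in\bG$. Differentiating along the curves $\Gamma^Y_t$ gives $\lb\LP(\sD\phi\,w),Yw\rb=0$ for all $\phi\in\cD$ and $Y\in\fg$. Lemma~\ref{lem:Lie} implies $\LP(\sD\phi\,w)=0$. By \eqref{eq:La}, $L_aw=0$ for every $a$. Then $\fg w=0$, which contradicts Lemma~\ref{lem:Lie}.

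So some $(w,\chi)\in\overline{\mathcal J}$ has $B(w,w)\neq0$. If $\chi=cw$, then the flow \eqref{eq:var} with $a=0$ gives
\[
\chi(t)-cw(t)=-2tB(w,w)+o(t).
\]
Since $B(w,w)\perp w$, the pair $(w(t),\chi(t))$ is linearly independent for small $t>0$. Independence is an open condition, so $\mathcal J$ contains an independent pair $(w,\chi)$.

The average of a field in $\cH$ over all rotations is of the form $\varphi(|x|)x$. It is therefore a gradient, and hence zero. As $SO(3)$ is connected, we can rotate the pair so that $\lb\phi_-,w\rb=0$.

\textbf{Step 2}: a nondegenerate critical point.
If a curve through $0$ has derivatives $(w,\chi)$, then its image under $\cK$ has derivatives
\[
\Theta(w,\chi)=\big(\lb\phi_-,w\rb,\ \lb\phi_-,\chi\rb+\cK''(0)(w,w)\big).
\]
Differentiating $\mu_-\cK=\cK\circ\Phi_-$ twice shows that $\cK''(0)(w,\cdot)$ is bounded on every $H^{-k}$. So it is given by a smooth field. Clearly $\Theta'$ is onto, and Lemma~\ref{lem:control} provides a family $\Gamma_s$, $s\in\R^2$.

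Write $\Theta(w,\chi)=(0,\beta)$. Fix a small $s_2\neq0$ with $\beta s_2\geq0$, and let $s_1$ run through $[-|s_2|,|s_2|]$. On this segment the first component of $\Theta(\Gamma_sw,\Gamma_s\chi)$ changes sign, while the second does not vanish. By Lemma~\ref{lem:fast}, the same holds with the protocol maps $\Phi_{s,k}$ in place of $\Gamma_s$, for large $k$. The intermediate value theorem finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:program}}
Call a bounded function $q:\cB\to\mathbb C$ \emph{computable} if there are protocol maps $\Psi_j$ defined on $\cB$ and positive numbers $\eps_j\to0$ such that $\Psi_j/\eps_j\to q\psi_-$ uniformly on $\cB$. By \eqref{eq:K}, $\cK$ is computable. Positive multiples and uniform limits of computable functions are computable. Put
\[
R=1+\frac{|\pi_-|+|\pi_+|}{1-2^{-\sigma}} .
\]

\textbf{Step 1}: output.
Let $q$ be computable and $c\in\R$. We claim that, on the set $\{|cq|\leq1\}$, the map $\cU(cq)$ is a uniform limit of maps of protocols with size at most $R$ and factor at least $2$.

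By \eqref{eq:iter} we may replace $(\Psi_j,\eps_j)$ by $(\Phi_-^{n_j}\circ\Psi_j,\ \mu_-^{n_j}\eps_j)$, with arbitrary $n_j$. By \eqref{eq:size} we can thus assume that the sizes are at most $1+|\pi_-|/(1-2^{-\sigma})$.

As $O$ runs through the rotations, $\lb\phi_+,O\psi_-\rb$ has mean zero and is not identically zero. So it takes all values in some interval $[-\rho,\rho]$ with $\rho>0$. Choose $m_j\to\infty$ such that $\mu_+^{m_j}\eps_j$ is bounded and at least $1+|c|/\rho$. Then choose rotations $O_j$ with $\mu_+^{m_j}\eps_j\lb\phi_+,O_j\psi_-\rb=c$. The maps $v_j=\mu_+^{m_j}O_j\Psi_j$ are uniformly bounded, and $\lb\phi_+,v_j\rb\to cq$ uniformly. By \eqref{eq:U},
\[
\Phi_+^{m_j}\circ O_j\circ\Psi_j\to\cU(cq)\qquad\text{uniformly on }\{|cq|\leq1\}.
\]
The bound on the size follows from \eqref{eq:size}.

\textbf{Step 2}: multiples and squares.
Let $q$ be computable and $c\in\R$. For small $\eps>0$, Step 1 and \eqref{eq:K} show that $\cK(\cU(\eps cq))$ and $\cK(\Phi_{\rm f}(\cU(\eps q)))$ are computable. Divide the first by $\eps$ and let $\eps\to0$. Since $(\cK\circ\cU)'(0)\neq0$, all real multiples of $q$ are computable. Divide the second by $\eps^2$. By Lemma~\ref{lem:fold}, $q^2$ is computable.

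\textbf{Step 3}: constants.
Let $w$ solve the linearized equation of $\pi_-$ with $w(0)=\psi_-$. Let $\varrho\in C_c^\infty(0,t_{\pi_-})$ have integral one. If we add $b\varrho w$ to the force of $\pi_-$, the map of this protocol becomes
\[
x\mapsto T_-x+b\mu_-\psi_-+O(\|x\|^2+b^2).
\]
Take $b=c\eps_j$, compose with $\Psi_j$, and divide by $\mu_-\eps_j$. It follows that $q+c$ is computable.

By Steps 2 and 3, $P(\cK)$ is computable for every elementary $P$. Step 1 now gives the theorem. \qed

\medskip
We shall use the following elementary approximations of the sign function. The polynomial $p(z)=(z^2-1)^2-1$ is an increasing bijection of $[-1,0]$. Its fixed points there are $-1$, $z_*=(1-\sqrt5)/2$ and $0$, and $p'(-1)=p'(0)=0$. Hence $[-1,z_*)$ and $(z_*,0]$ lie in the open complex basins of attraction of $-1$ and $0$, respectively. Put
\begin{equation}\label{eq:sigmoid}
\varsigma_k(z)=1+2p^{\circ k}(z_*+z/4).
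\end{equation}
Then $\varsigma_k$ maps $[-1,1]$ into itself. Moreover, $\varsigma_k\to\pm1$ locally uniformly on a complex neighborhood of $\pm(0,1]$.

\section{Non-existence of probabilistically strong solutions}\label{sec:A}

\subsection{Construction of the stages}
Choose $\delta_0\in(0,1)$ with the following property. For every $s\in[0,2)$, all data in \eqref{eq:mild} whose three norms are at most $\delta_0$ have a mild solution on $[s,2]$ with values in $\frac12\cB$. Choose $\delta>0$ such that
\begin{equation}\label{eq:delta}
|x|\leq6\delta\ \text{ and }\ |A^{1/2}x|\leq6\delta\qquad\Longrightarrow\qquad\|x\|\leq\delta_0 .
\end{equation}
Let $S_*$ be a dilation whose factor satisfies $\Lambda_*^{-\sigma}(R+3)\leq\min(\delta,1/2)$, and put $e_*=S_*\cU'(0)$.

\emph{The waiting protocol.}
We need a neutral protocol $\pi_0$ of duration $2$, without frame change, whose force vanishes on $[0,1]$ and has norm at most $\delta_0$ in $L^1(\cX)$. Its map $\Phi_0$ should satisfy $\lb\phi_-,\Phi_0'(0)e_*\rb\neq0$. By Lemma~\ref{lem:control}, $\lb e^{-A}\phi_-,\Gamma e^{-A}e_*\rb\neq0$ for some $\Gamma\in\bG$. By Lemma~\ref{lem:fast}, the last requirement therefore holds for some background $a$ supported in $(1,2)\times\R^3$. For the background $\theta a$, the number $\lb\phi_-,\Phi_0'(0)e_*\rb$ is an entire function of $\theta$. So it is nonzero for some arbitrarily small $\theta>0$. This defines $\pi_0$, and $|\pi_0|\leq3$.

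\emph{The two states.}
Put $\cK_0=\cK\circ\Phi_0$. Choose $e=\pm e_*$ such that $\cK_0'(0)e>0$. Choose a small real $r\neq0$ with the same sign $\pm$, and a small $\bar b>0$. Put
\[
\cC=\{S_*\cU(rz):z\in[-1,1]\},\qquad U_\pm=S_*\cU(\pm r),\qquad y_\pm=\cK_0(U_\pm).
\]
If $|r|\leq1/2$ and $\bar b$ are small enough, then $y_-<y_+$, and the derivative of $b\mapsto\cK_0(x+be)$ is bounded below by a positive constant for $x\in\cC$ and $|b|\leq\bar b$. Let $p_0(y)=c(y-y_-)(y-y_+)$, with $c>0$ so small that $|p_0(\cK)|\leq1$ on $\cB$. This polynomial is elementary. Put
\[
Y(x,b)=p_0\big(\cK_0(x+be)\big).
\]
After decreasing $\bar b$, we have
\begin{equation}\label{eq:xor}
\sgn Y(U_\pm,b)=\pm\sgn b\qquad\text{for }0<|b|\leq\bar b .
\end{equation}
Moreover, uniformly in $x\in\cC$ and $d>0$,
\begin{equation}\label{eq:thin}
\{|b|\leq\bar b:|Y(x,b)|<d\}\ \text{ is covered by two intervals of length }Cd .
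\end{equation}

\emph{Noise in the waiting protocol.}
For a c\`adl\`ag function $b:[0,2]\to[-\bar b,\bar b]$ with $b(0)=0$, let $\Phi_0^b$ be the map of $\pi_0$ with the additional forcing $e\,db$. This means that in \eqref{eq:mild} we take
\[
\zeta(t)=b(t)e-\int_0^tAe^{-(t-s)A}e\,b(s)\,ds .
\]
We may assume that $\sup\|\zeta\|\leq\delta_0$ for all such $b$, and that $\|x\|+\bar b\|e\|\leq\delta_0/2$ on $\cC$. Given $\kappa_n\in(0,1/2)$, call $b$ \emph{$n$-good for $x\in\cC$} if it takes values in $[-\bar b,\bar b]$, is constant on $[\kappa_n,2]$, and satisfies $|Y(x,b(2))|\geq8^{-n}$.

\begin{lemma}\label{lem:stage}
There are $\rho_n\in(0,|U_+-U_-|/4)$ for $n\geq0$, and $\kappa_n\in(0,1/2)$ and protocols $\pi_n$ with $|\pi_n|\leq R$ for $n\geq1$, such that the following hold. Put $\Xi_n=S_*\Phi_{\pi_n}$ and $\eps_n=\frac12\min(\rho_{n-1},\rho_n)$.
\begin{enumerate}[\rm(a)]
\item $\Xi_n$ is defined at every real point of $\cB$, and maps it to within $\eps_n$ of $\cC$.
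\item If $b$ is $n$-good for $x\in\cC$, then $\Xi_n\circ\Phi_0^b$ is defined on the ball of radius $2\rho_n$ around $x$. It maps this ball to within $\eps_n$ of $U_{\sgn Y(x,b(2))}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set
\[
K_n=\{\Phi_0(x+be):x\in\cC,\ |b|\leq\bar b,\ |Y(x,b)|\geq8^{-n}\}
\]
is compact. So there is $\eta_n>0$ such that, on the complex $\eta_n$-neighborhood of $K_n$, the functions $\varsigma_k(p_0(\cK))$ converge uniformly to a locally constant function with values $\pm1$.

Let $b$ be constant on $[\kappa_n,2]$. Then $\zeta(t)-b(2)e^{-tA}e$ is bounded on $[0,\kappa_n]$ and is $O(\kappa_n)$ afterwards. By \eqref{eq:bilinear} and the singular Gronwall lemma,
\[
\|\Phi_0^b(x')-\Phi_0(x+b(2)e)\|\leq C\big(\|x'-x\|+\kappa_n\big)
\]
for $x\in\cC$ and $\|x'-x\|\leq\delta_0/2$. Choose $\rho_n$ and $\kappa_n$ so small that this is less than $\eta_n$ when $\|x'-x\|<2\rho_n$. Finally, apply Theorem~\ref{thm:program} to $P=r\,\varsigma_k\circ p_0$, with $k$ large and $\eps$ small.
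\end{proof}

\subsection{The force and the noise}
Let $\Pi_n$ consist of $\pi_0$, followed by $\pi_n$ and by the frame change $S_*$. By \eqref{eq:size}, $|\Pi_n|\leq\delta$, and $\Lambda_{\Pi_n}^{-\sigma}\leq1/2$. We run these protocols in reverse order, as in \eqref{eq:stages}. This defines $f$.

The noise acts only in the windows $I_n=(t_n,t_n+\ell_n^{2\gamma}\kappa_n]$. In the Wiener case and in the jump case, respectively, put
\[
b_n(t)=c_n\int_0^t\mathbf 1_{I_n}\,dW,\qquad b_n(t)=c_n\Nt\big(Z_n\times(I_n\cap[0,t])\big).
\]
Choose $c_n>0$ such that the final value $b_n^*$ has variance $16^{-n}$. In the jump case choose $\nu(Z_n)<\infty$ so large that the distribution function of $4^nb_n^*$ is uniformly within $2^{-n}$ of the standard normal one. Define
\[
M=\sum_{n\geq1}b_n\,R_n^{-1}e .
\]
Since $|R_n^{-1}e|=\ell_n^\sigma|e|$, this noise has the form \eqref{eq:data}. In the variables of stage $n$, it acts during that stage as $e\,db_n$. Doob's inequality and \eqref{eq:thin} give
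\begin{equation}\label{eq:good}
\sup_{x\in\cC}\Prob(b_n\text{ is not $n$-good for }x)\leq C2^{-n},
\end{equation}
where $b_n$ is read in the time variable of stage $n$. Let $\xi_n=1$ if $b_n^*\geq0$, and $\xi_n=-1$ otherwise. Then $\E\xi_n\to0$.

\begin{proposition}[Rigidity]\label{prop:rigid}
Let $(u,\tau)$ be a Leray--Hopf solution on any stochastic basis carrying the noise. Then there are $\cF_{t_n}$-measurable signs $s_n$ such that, almost surely, for all large $n$,
\[
\|R_nu(t_n)-U_{s_n}\|\leq\rho_n\qquad\text{and}\qquad s_{n-1}=\xi_ns_n .
\]
\end{proposition}

\begin{proof}
Put $X_n=R_nu(t_n)$ on $\{t_n<\tau\}$. Let $s_n=1$ if $t_n<\tau$ and $|X_n-U_+|<|X_n-U_-|$, and let $s_n=-1$ otherwise.

\textbf{Step 1}: every solution becomes regular.
We use the variables of stage $n$, on the interval from the original time $0$ to the time $1$ of this stage. On this interval the force has $L^1(\cH)$-norm at most $\delta(1+\frac12+\dots)=2\delta$. The expected quadratic variation of the noise is at most $C16^{-n}$.

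Let $\mathcal E(t)$ be the right-hand side of \eqref{eq:energy}, started at the original time $0$. Up to the first time at which $\mathcal E\geq36\delta^2$, we have $|u_n(\cdot-)|\leq6\delta$. So until then the force contributes at most $24\delta^2$ to $\mathcal E$. By the inequalities of Doob and Markov, the two noise terms reach $12\delta^2$ with probability at most $C16^{-n}$. By the Borel--Cantelli lemma, almost surely for all large $n$, we have $t_{n-1}<\tau$ and $\mathcal E<36\delta^2$ on the whole interval.

For such $n$, $|u_n|\leq6\delta$ on $[0,1]$ and $\int_0^1|A^{1/2}u_n|^2\leq18\delta^2$. By \eqref{eq:delta} there is $s\in[1/2,1]$ such that $\|u_n(s)\|\leq\delta_0$ and the energy inequality holds from $s$. No noise acts in stage $n$ after time $s$. By the choice of $\delta_0$ and Lemma~\ref{lem:stage}(a), the mild solution started from $u_n(s)$ exists until the end of the stage. By Lemma~\ref{lem:LH}(2) it coincides with $u_n$. Hence $X_{n-1}$ is within $\rho_{n-1}$ of $\cC$. Moreover, $u$ continues to agree with this mild solution as long as both exist.

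\textbf{Step 2}: every solution approaches $U_\pm$.
Fix a dense sequence in $\cC$. Let $x_n$ be its first element at distance less than $2\rho_n$ from $X_n$, and put $x_n=U_+$ if there is none. Then $x_n$ is $\cF_{t_n}$-measurable, and so it is independent of $b_n$. By \eqref{eq:good} and the Borel--Cantelli lemma, almost surely $b_n$ is $n$-good for $x_n$, $U_+$ and $U_-$ for all large $n$. Step 1 and Lemma~\ref{lem:stage}(b) show that, for all large $n$,
\[
X_{n-1}=\Xi_n\big(\Phi_0^{b_n}(X_n)\big),
\]
and that this point is within $\rho_{n-1}$ of $U_+$ or $U_-$. This proves the first assertion. For the second, apply Lemma~\ref{lem:stage}(b) again with $x=U_{s_n}$, and use \eqref{eq:xor}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
(1) Suppose that a Leray--Hopf solution exists. By Proposition~\ref{prop:rigid} there is $n$ such that, with probability at least $3/4$,
\[
s_n=Z_m:=\xi_{n+1}\cdots\xi_ms_m\qquad\text{for all }m>n .
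\]
Thus $\E|s_n-Z_m|\leq1/2$. Let $\mathscr G_m$ be generated by $\mathscr G$ and the increments of the noise after $t_{m-1}$. The sign $\xi_m$ is independent of $\mathscr G_m\vee\cF_{t_m}$, and all other factors of $Z_m$ are measurable with respect to this $\sigma$-algebra. Hence $|\E[Z_m\mid\mathscr G_m]|\leq|\E\xi_m|$, and
\[
\limsup_{m\to\infty}\E\big|\E[s_n\mid\mathscr G_m]\big|\leq\tfrac12 .
\]
On the other hand, the $\mathscr G_m$ increase to the $\sigma$-algebra generated by $\mathscr G$ and the whole noise. By assumption, $s_n$ is measurable with respect to its completion. By martingale convergence the left-hand side equals $\E|s_n|=1$. This is a contradiction.

(2) Let $s_0$ be a uniform sign, independent of the noise, and put $s_n=s_0\xi_1\cdots\xi_n$. Each $s_n$ is independent of the whole noise. Let $(\cF_t)$ be the augmented filtration generated by the noise up to time $t$ and by the $s_n$ with $t_n\leq t$. Given the noise up to time $t$, any one of these signs determines the others. So future increments of the noise are independent of $\cF_t$.

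Let $\tau$ be the first time at which some $|b_n|$ exceeds $\bar b$, or some window $I_n$ closes and $b_n$ fails to be $n$-good for $U_+$ or for $U_-$. Put $\tau=t_0$ if this never happens. By \eqref{eq:good}, $\tau>0$ almost surely.

Consider a stage with $t_{n-1}<\tau$. By Lemma~\ref{lem:stage}(b) and \eqref{eq:xor}, the map $\Xi_n\circ\Phi_0^{b_n}$ sends the closed ball of radius $\rho_n$ around $U_{s_n}$ into the ball of radius $\rho_{n-1}$ around $U_{s_{n-1}}$. By Cauchy's estimate, its Lipschitz constant there is at most $\eps_n/\rho_n\leq1/2$. So the mild solutions started at $t_m$ from $R_m^{-1}U_{s_m}$ converge as $m\to\infty$. The limit $u$ is an adapted mild solution on $(0,\tau)$, with $|u(t_n)|\leq C\ell_n^\sigma$ on $\{t_n<\tau\}$. Lemma~\ref{lem:LH}(1) completes the proof. \qed

\section{Non-uniqueness in law}\label{sec:B}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
\textbf{Step 1}: a protocol with two attracting fixed points.
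Choose a small real $c$, with the sign of $(\cK\circ\cU)'(0)$, and a small $r>0$. Then $\pm c\cK(\cU(\pm r))\in(0,1]$. By \eqref{eq:sigmoid}, $\varsigma_k(c\cK)\to\pm1$ uniformly on disjoint balls of some radius $2\rho$ around $\cU(\pm r)$. Theorem~\ref{thm:program}, with $P(z)=r\varsigma_k(cz)$ and $k$ large, gives a protocol $\pi$ which maps each of these balls into the concentric ball of radius $\rho/4$. By Cauchy's estimate, $\Phi_\pi$ has real fixed points $x_+\neq x_-$ with $\|\Phi_\pi'(x_\pm)\|\leq1/4$.

We take $\Pi_n=\pi$ for all $n$ in \eqref{eq:stages}. This defines $f$, $t_n$ and $R_n$.

\textbf{Step 2}: pathwise stability.
For $t\in(0,1]$, let $\|v\|_t$ be the $\cX$-norm of the dilation of $v$ with factor $t^{1/(2\gamma)}$. For $t$ in stage $n$ this norm is comparable to $\|R_nv\|$, uniformly in $n$. Moreover,
\begin{equation}\label{eq:weights}
|v|\leq Ct^{\frac\sigma{2\gamma}}\|v\|_t,\qquad\|v\|\leq Ct^{\frac{\sigma-3/4}{2\gamma}}\|v\|_t,\qquad\|v\|_t\leq Ct^{-\frac\sigma{2\gamma}}\|v\| .
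\end{equation}
Fix $n_0$ with $t_{n_0}\leq1$, and write $[\![v]\!]=\sup_{0<t\leq t_{n_0}}\|v(t)\|_t$. Given $\zeta$, we look for $u=v+\zeta$ with
\[
\partial_tv+Av+B(v+\zeta,v+\zeta)=f
\]
in the mild sense. In the variables of a stage, the solution depends holomorphically on $(v(0),\zeta)$ near $(x_\pm,0)$. So there is $\eta>0$ such that, if $[\![\zeta]\!]\leq\eta$, every stage acts on a fixed closed ball around $x_\pm$ as a contraction with constant $1/2$, depending on $\zeta$ in a Lipschitz way.

Start from $R_m^{-1}x_\pm$ at time $t_m$ and let $m\to\infty$. We obtain solutions $u^\pm[\zeta]$ on $(0,t_{n_0}]$. Their values at time $t$ depend only on $\zeta|_{(0,t]}$. With constants independent of $n_0$,
\begin{equation}\label{eq:Lip}
\begin{gathered}
[\![u^\pm[\zeta]]\!]\leq C,\qquad[\![u^\pm[\zeta]-u^\pm[\zeta']]\!]\leq C[\![\zeta-\zeta']\!],\\
\|R_nu^\pm[\zeta](t_n)-x_\pm\|\leq C\sup_{t\leq t_n}\|\zeta(t)\|_t .
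\end{gathered}
\end{equation}
For general $\zeta$ we first replace $\zeta(t)$ by $\min(1,\eta/\|\zeta(t)\|_t)\,\zeta(t)$. Then \eqref{eq:Lip} remains valid.

\textbf{Step 3}: a stochastic fixed point.
Let $\zeta$ be an adapted c\`adl\`ag $\cX$-valued process on $(0,t_{n_0}]$ with $\E[\![\zeta]\!]^2<\infty$. Put $u=u^\pm[\zeta]$ and
\[
\zeta_1(t)=\int_0^te^{-(t-s)A}G(u)\,dW,\qquad\zeta_2(t)=\int_0^t\!\!\int_Ze^{-(t-s)A}J(u(s-))(z)\,\Nt(dz,ds).
\]
We have $\cX=D(A^{3/(8\gamma)})$ and $3/(8\gamma)<1/2$. So the factorization method \cite{DZ} for high moments, followed by Lenglart's inequality, bounds the second moment of the $C([0,1];\cX)$-norm of a Wiener convolution by that of the supremum of its integrand in $\cL_2(U,\cH)$. By scaling,
\[
\E\sup_{s\leq t}\|\zeta_1(s)\|_t^2\leq Ct^{1-\sigma/\gamma}\,\E\sup_{s\leq t}\|G(u(s))\|^2_{\cL_2(U,\cH)}\leq Ct^{1/2}\big(1+\E[\![u]\!]^2\big).
\]
The maximal inequality for contraction semigroups \cite{PZ} and \eqref{eq:weights} give
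\[
\E\sup_{s\leq t}\|\zeta_2(s)\|_t^2\leq Ct^{-\sigma/\gamma}\,\E\int_0^t\big(1+\|u(s)\|^2\big)\,ds\leq Ct^{1-3/(4\gamma)}\big(1+\E[\![u]\!]^2\big).
\]
The same bounds hold for differences, without the constant term. The norms $\|\cdot\|_s$ and $\|\cdot\|_t$ are comparable for $s\in[t/2,t]$, and both powers of $t$ are at least $1/4$. We sum over dyadic values of $t$ and use \eqref{eq:Lip}. For large $n_0$ it follows that $\zeta\mapsto\zeta_1+\zeta_2$ is a contraction for the norm $(\E[\![\zeta]\!]^2)^{1/2}$. Let $\zeta^\pm$ be its fixed point. The same sum shows that $\|\zeta^\pm(t)\|_t\to0$ almost surely as $t\downarrow0$.

Let $\tau$ be the first time at which $\|\zeta^+(t)\|_t$ or $\|\zeta^-(t)\|_t$ reaches $\eta$, or $t_{n_0}$ if there is no such time. Then $\tau>0$, and the truncation is inactive before $\tau$. So $u^\pm=u^\pm[\zeta^\pm]$ are mild solutions on $(0,\tau)$. By \eqref{eq:weights} and Lemma~\ref{lem:LH}(1), they are Leray--Hopf solutions with equality in \eqref{eq:energy}. The last estimate in \eqref{eq:Lip} gives $R_nu^\pm(t_n)\to x_\pm$ almost surely.
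\end{proof}

\end{document}
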